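\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\z}{\mathbf z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\bin}{b^{\mathrm{in}}}
\newcommand{\bout}{b^{\mathrm{out}}}
\DeclareMathOperator{\diag}{diag}
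\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\allowdisplaybreaks

\begin{document}

\title[Rotating patches with prescribed holes and angular velocity]{Uniformly Rotating Vortex Patches with Prescribed Holes\\ and Prescribed Angular Velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $\Omega\in(0,\frac12)$ and every $N\geq2$, the planar Euler equations admit a connected patch of unit vorticity that has exactly $N$ holes, has analytic boundary, and rotates with angular velocity $\Omega$. No other value of $\Omega$ is possible. More generally, every finite topological type with at least one hole occurs at every such $\Omega$, and so do patches with infinitely many holes. The previously known patches with several holes are $m$-fold symmetric and have no central hole; we show that this geometry forces $\Omega>\frac12-\frac5m$. We also extend the theorem of Baroncini, Cantero, Garc\'ia, Hassainia and Mateu on collapsing polygons of concentrated inner components from the range $\frac1{m+2}<\alpha<\frac12$ to the whole range $0<\alpha<1$.

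The main construction inserts small ellipses, one after another, at stagnation points of the rotating flow. Each insertion creates new stagnation points, and their Hessians can be moved away from resonance without changing $\Omega$.
\end{abstract}

\maketitle

\section{Introduction}

We identify $\R^2$ with $\C$ and consider the incompressible Euler equations in vorticity form,
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp(\N*\omega),\qquad \N(x):=\frac1{2\pi}\log|x|,
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$. Bounded, compactly supported data generate unique global weak solutions \cite{Y63}. Such a datum $\omega_0$ \emph{rotates with angular velocity $\Omega$} if its solution is $\omega_0(e^{-i\Omega t}x)$.

\subsection{Vortex patches and rotating states}
A bounded open set $D$ is a \emph{V-state} if $\one_D$ rotates. Its \emph{holes} are the bounded components of $\C\setminus\overline D$. We call $D$ \emph{admissible} if there is a finite family of pairwise disjoint $C^1$ Jordan curves such that $D$ consists of the points enclosed by an odd number of them and lying on none. An admissible set has a hole exactly when one of its boundary curves encloses another.

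Disks and annuli centered at the origin rotate with any angular velocity, and Kirchhoff's ellipses are the classical nonradial examples. Simply connected V-states bifurcating from the disk were found by Burbea \cite{B82} and studied further in \cite{HMV13,CCG16,HMW20}. V-states with one hole were obtained by bifurcation from annuli in \cite{HHMV16}. Disconnected ones arise from the desingularization of point vortices \cite{T85,HM17,G21,HW22}.

The angular velocity is restricted by a theorem of G\'omez-Serrano, Park, Shi and Yao \cite{GPSY21}: \emph{a V-state with $C^1$ boundary, connected or not, is radially symmetric up to a translation whenever $\Omega\leq0$ or $\Omega\geq\frac12$.} A connected V-state with two or more holes must therefore have $0<\Omega<\frac12$.

\subsection{Configurations with several holes}
Baroncini, Cantero, Garc\'ia, Hassainia and Mateu \cite{BCGHM26} constructed, for $m\geq2$ and $\sigma\in\{0,1\}$, rotating vorticities
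\begin{equation}\label{polygon}
\omega_0=\one_{\mathcal D_1}-\frac1{\pi\eps^2}\sum_{j=1}^m\one_{\mathcal D_{2,j}},\qquad
\mathcal D_{2,j}=e^{i\pi(\sigma+2j-2)/m}\,(d+\eps\mathcal D_2).
\end{equation}
In their theorem $d=\eps^\alpha$ with $\frac1{m+2}<\alpha<\frac12$. As $\eps\to0$, the domains $\mathcal D_1,\mathcal D_2$ tend to the unit disk in $C^{1,\nu}$, and
\begin{equation}\label{Lambda}
\Omega=\frac{1-m}{4\pi\eps^{2\alpha}}+\frac{\Lambda_\eps}{\eps^\alpha},\qquad\Lambda_\eps\to0 .
\end{equation}
The inner components carry large negative vorticity, and the existence of V-states with several genuine holes was left open.

Xue and Zhan \cite{XZ26} then found such V-states by removing from the disk a small copy of a co-rotating polygon of $m$ patches. Their solutions are $m$-fold symmetric and have $m$ holes, and their angular velocities are close to a number in $(\frac12-\frac1{2m},\frac12)$. To our knowledge, no connected V-state with several holes was known outside this regime.

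\subsection{Main results}
Our first theorem shows that the topology and the angular velocity can be prescribed independently.

\begin{theo}\label{main}
Let $0<\Omega<\frac12$.
\begin{enumerate}
\item For every admissible set $G$ with at least one hole, there is a homeomorphism of the plane that maps $G$ onto a V-state with angular velocity $\Omega$ and real-analytic boundary.
\item For every $m\geq1$ and every $k\in\{0,1,2,\dots\}\cup\{\infty\}$, there is a connected, $m$-fold symmetric V-state with angular velocity $\Omega$ and exactly $1+km$ holes. Its boundary consists of disjoint real-analytic Jordan curves and, when $k=\infty$, of $m$ further points at which the holes accumulate.
\end{enumerate}
\end{theo}

Together with the rigidity theorem quoted above, this determines the range of angular velocities.

\begin{cor}\label{cor}
Let $N\geq2$ be an integer and let $\Omega\in\R$. A connected V-state with $C^1$ boundary, exactly $N$ holes and angular velocity $\Omega$ exists if and only if $0<\Omega<\frac12$.
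\end{cor}

For large $m$, the numbers $1+km$ are the only possible ones.

\begin{theo}\label{obstruction}
Let $0<\Omega\leq\frac12-\frac5m$. Let $D$ be a connected, admissible, $m$-fold symmetric V-state with angular velocity $\Omega$ and at least one hole. Then the origin lies in a hole, and the number of holes is congruent to $1$ modulo $m$.
\end{theo}

In particular, a symmetric polygon of exactly $m$ genuine holes requires $\Omega>\frac12-\frac5m$. Thus Corollary \ref{cor} cannot be reached by continuing the families of \cite{BCGHM26,XZ26} within their symmetry class.

Finally, we remove the restrictions on $\alpha$ in \cite{BCGHM26}. No power law between $d$ and $\eps$ is needed.

\begin{theo}\label{polytheo}
Let $m\geq2$ and $\sigma\in\{0,1\}$. There are $c_0,C>0$ with the following property. Let $\eps,d>0$ satisfy
$$\chi:=d^2+\eps^2/d^2\leq c_0 .$$
Then there are simply connected domains $\mathcal D_1,\mathcal D_2$ such that:
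\begin{enumerate}
\item their boundaries are real-analytic and lie within $C\chi$ of the unit circle in $C^3$;
\item $\mathcal D_1$ is $m$-fold symmetric and symmetric about the real axis, and the closures of the sets $\mathcal D_{2,j}$ are pairwise disjoint and contained in $\mathcal D_1$;
\item the vorticity \eqref{polygon} rotates with some angular velocity $\Omega$.
\end{enumerate}
Moreover, one may impose either one of the normalizations
$$
\text{\rm(a)}\quad\Omega=\frac{1-m}{4\pi d^2},\qquad\qquad
\text{\rm(b)}\quad|\mathcal D_1|=|\mathcal D_2|=\pi .
$$
In case {\rm(b)}, $\Omega=\frac{1-m}{4\pi d^2}\,(1+O(\chi))$.
\end{theo}

\begin{rem}[On the range of $\alpha$]
With $d=\eps^\alpha$, case (a) gives every conclusion of \cite[Theorem 1.1]{BCGHM26} for all $0<\alpha<1$, with $\Lambda_\eps=0$ in \eqref{Lambda}. This is the entire regime in which the inner components collapse to the origin while being small compared with their mutual distances. For $\alpha<0$ they would leave $\mathcal D_1$, and for $\alpha>1$ they would overlap. Case (b) is the normalization used in the proof in \cite{BCGHM26}. It is also available for all $0<\alpha<1$, and it gives $\Lambda_\eps\to0$ for $\alpha<\frac23$.
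\end{rem}

\begin{rem}[Patches without holes]
The hole in Theorem \ref{main}(1) is used to start the construction. We do not know whether a union of several simply connected components can rotate with an arbitrary $\Omega\in(0,\frac12)$.
\end{rem}

\subsection{Outline of the proof}
Fix $\Omega$. We first choose concentric circles for which exactly one Fourier mode is resonant, and bifurcate from them. The circles of stagnation points then break up, and nondegenerate extrema of the relative stream function appear.

Near such an extremum the flow is almost linear, and a suitable ellipse is a steady patch in this linear flow. A small copy of it can be glued in, unless the smaller eigenvalue $b$ of the Hessian belongs to a countable resonant set. The ellipse creates new extrema, both inside and outside itself. The key point is that their eigenvalues are strictly increasing functions of $b$. If $b$ can be varied among solutions with the given $\Omega$, then so can the new eigenvalues. Resonances can therefore be avoided at every step, and the procedure never stops.

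Several ingredients come from earlier work. The first step is a Crandall--Rabinowitz argument \cite{CR71} that extends the one in \cite{HHMV16} to several circles, with a radius as the parameter as in \cite{GS19}. Steady ellipses in linear flows are classical \cite{MS71,K81}, and the diagonalization of the linearized problem at an ellipse goes back to Love \cite{L93}. Rescaling a small component before applying the implicit function theorem is the method of \cite{HM17}, and a triangular limiting system also appears in \cite{XZ26}. Theorem \ref{obstruction} is an analogue of Park's bound $\frac12-\Omega\leq C/m$ for nonradial simply connected V-states \cite{P22}. Like \cite{EJ20,P22}, its proof uses that the stream function of a highly symmetric vorticity is almost radial.

\subsection{Organization of the paper}
Section \ref{sec:form} sets up the nonlinear operator. Section \ref{sec:limit} studies the two limiting configurations, the ellipse and the concentric circles. Section \ref{sec:insert} contains the gluing step and the proof of Theorem \ref{main}. Theorems \ref{obstruction} and \ref{polytheo} are proved in Sections \ref{sec:obs} and \ref{sec:poly}. Appendix \ref{app} establishes the smoothness of the potentials.

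\section{Formulation of the problem and functional framework}\label{sec:form}

\subsection{Stream-function formulation}
The relative stream function of $\omega_0$ is
$$\psi:=\N*\omega_0-\tfrac\Omega2|x|^2\in C^1(\C).$$
The vorticity $\omega_0$ rotates with angular velocity $\Omega$ if and only if $\operatorname{div}(\omega_0\nabla^\perp\psi)=0$. Suppose that $\omega_0=\sum_\Gamma\gamma_\Gamma\one_{U_\Gamma}$, where the $\gamma_\Gamma$ are nonzero constants and the $U_\Gamma$ are the interiors of finitely many disjoint $C^1$ Jordan curves $\Gamma$. Then the condition says that $\psi$ is constant on each $\Gamma$.

We use the following case of \cite[Theorem 3.1$'$]{KNS78}, which was applied to V-states in \cite{HMW20}. \emph{Let $\psi$ be $C^1$ near a $C^2$ curve $\Gamma$ and $C^2$ up to $\Gamma$ from each side, with $\Delta\psi$ constant on each side. If $\psi$ is constant and $\nabla\psi\neq0$ on $\Gamma$, then $\Gamma$ is real-analytic.} Our curves will be $C^3$, so the one-sided regularity follows from Schauder theory. To obtain analyticity we therefore only have to check that $\nabla\psi\neq0$ on the curves.

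\subsection{Function spaces and the nonlinear operator}
Let $\T=\R/2\pi\mathbb Z$, fix $m\geq1$, and put $R:=e^{2\pi i/m}$. Define
$$
\X:=\{z\in H^4(\T;\C):z(-\vt)=\overline{z(\vt)}\},\qquad
\X_m:=\{z\in\X:z(\vt+\tfrac{2\pi}m)=Rz(\vt)\}.
$$
Let $\Y$ be the space of even real functions in $H^4(\T)$ modulo constants, and let $\Y_m$ be its $\frac{2\pi}m$-periodic subspace. We identify their elements with functions of zero mean. For a counterclockwise embedding $z$, we write $U_z$ for the enclosed domain and $P_z:=\N*\one_{U_z}$.

A \emph{configuration} is a tuple $\z=(z_1,\dots,z_J)\in\X_m^L\times\X^{J-L}$ of counterclockwise embeddings such that the curves
$$z_i(\T)\quad(i\leq L),\qquad R^jz_i(\T)\quad(i>L,\ 0\leq j<m)$$
are pairwise disjoint. Configurations form an open set. The components of the complement of the curves are called \emph{regions}. Let $D=D_\z$ be the admissible set bounded by the curves. Then $\one_D=\sum_\Gamma\gamma_\Gamma\one_{U_\Gamma}$, where $\gamma_\Gamma=1$ if $\Gamma$ is enclosed by an even number of other curves and $\gamma_\Gamma=-1$ otherwise.

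Until the end of Section \ref{sec:insert}, the number $\Omega\in(0,\frac12)$ is fixed. The relative stream function $\psi_\z$ of $\one_D$ is invariant under $R$ and under conjugation. Hence
$$\F(\z):=(\psi_\z\circ z_i)_{1\leq i\leq J}$$
takes values in $\Y_m^L\times\Y^{J-L}$, and $D_\z$ is a V-state exactly when $\F(\z)=0$. The map $\F$ is smooth by Lemma \ref{potential}.

We fix neither the areas nor the parametrizations, so we shall only need derivatives to be surjective. We use two standard facts about Hilbert spaces. First, bounded surjective operators form an open set. Second, if $\G$ is smooth, $\G(0,w_0)=0$ and $D_w\G(0,w_0)$ is onto, then $\G(\eps,w(\eps))=0$ along some smooth curve with $w(0)=w_0$. This is the implicit function theorem on the orthogonal complement of the kernel.

\subsection{Regular states and sites}
\begin{defi}
A configuration $\z$ is a \emph{regular state} if $\F(\z)=0$, the derivative $D\F(\z)$ is onto, and $\nabla\psi_\z\neq0$ on all the curves.
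\end{defi}

Let $p\neq0$ be a real point that lies on none of the curves, and set
$$
(\gamma,\tau):=\begin{cases}(-1,\,1-2\Omega),&p\in D,\\ (1,\,2\Omega),&p\notin D.\end{cases}
$$
Then $-\gamma\Delta\psi_\z(p)=\tau\in(0,1)$. Suppose that $\partial_1\psi_\z(p)=0$. By the reflection symmetry, $\nabla\psi_\z(p)=0$ and
\begin{equation}\label{hess}
-\gamma D^2\psi_\z(p)=\diag(\tau-b,\,b)
\end{equation}
for some $b\in\R$. If $b\neq\tau$, the implicit function theorem continues $p$ and $b$ to smooth functions $p(\cdot)$ and $b(\cdot)$. They are defined on all nearby configurations, whether or not these solve $\F=0$.

The constant $b_*\in(0,\min\{\Omega,\frac12-\Omega\})$ in the next definition depends only on $\Omega$. It is fixed in Proposition \ref{ellipse}.

\begin{defi}
A point $p$ as above is a \emph{site} of the regular state $\z$ if $0<b<b_*$ and the derivative of $b(\cdot)$ at $\z$ does not vanish on $\ker D\F(\z)$.
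\end{defi}

The last condition says that $D(\F,b)(\z)$ is onto. Consequently, every zero of $\F$ close to a regular state is regular, and any finite collection of sites persists under such a perturbation.

\section{The limiting configurations and their linearized operators}\label{sec:limit}

\subsection{An ellipse in a linear flow}
For $\tau\in\{2\Omega,1-2\Omega\}$, $b\in\R$ and an embedding $\zeta\in\X$, set
\begin{equation}\label{Phi}
\Phi_{b,\zeta}(\xi):=P_\zeta(\xi)-\tfrac12\big((\tau-b)\xi_1^2+b\,\xi_2^2\big).
\end{equation}

\begin{pro}\label{ellipse}
There is $b_*\in(0,\min\{\Omega,\frac12-\Omega\})$ such that, for both values of $\tau$, there is a smooth family of ellipses $\zeta_b\in\X$, $0<b<b_*$, with the following properties. Write $\Phi:=\Phi_{b,\zeta_b}$.
\begin{enumerate}
\item On the ellipse, $\Phi$ is constant and $\nabla\Phi\neq0$.
\item The origin and a real point $\xi_*$ outside the ellipse are critical points of $\Phi$, with
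$$D^2\Phi(0)=\diag(1-\tau-\bin,\,\bin),\qquad -D^2\Phi(\xi_*)=\diag(\tau-\bout,\,\bout).$$
The functions $\bin(b)$ and $\bout(b)$ map $(0,b_*)$ into itself and have positive derivatives.
\item For all but countably many $b$, the derivative of $\zeta\mapsto\Phi_{b,\zeta}\circ\zeta$ at $\zeta_b$ maps $\X$ onto $\Y$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\zeta(\vt)=\lambda\cos\vt+i\sin\vt$ with $0<\lambda<1$. Then
\begin{equation}\label{ellpot}
(\partial_1-i\partial_2)P_\zeta(\xi)=
\begin{cases}
\dfrac{\xi_1-i\lambda\xi_2}{1+\lambda},&\xi\in U_\zeta,\\[3mm]
\dfrac{\lambda}{\xi+\sqrt{\xi^2+1-\lambda^2}},&\xi\notin U_\zeta,
\end{cases}
\end{equation}
where the root behaves like $\xi$ at infinity. Indeed, both expressions equal $\frac{\lambda}{1+\lambda}e^{-i\vt}$ at $\zeta(\vt)$, the first has $\bar\partial$-derivative $\frac12$, and the second is holomorphic and decays. We relate $b$ and $\lambda$ by
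\begin{equation}\label{blambda}
b=\frac{\lambda}{1+\lambda}-\frac{(1-\tau)\lambda^2}{1+\lambda^2}=\lambda-(2-\tau)\lambda^2+O(\lambda^3).
\end{equation}
This defines $\lambda$ as an increasing analytic function of $b$ near $0$, and we let $\zeta_b$ be the corresponding ellipse. Inside it,
\begin{equation}\label{inside}
\Phi(\xi)=\text{const}+\frac{1-\tau}{2(1+\lambda^2)}\,(\xi_1^2+\lambda^2\xi_2^2).
\end{equation}
This proves (1) and gives $\bin=(1-\tau)\lambda^2/(1+\lambda^2)$.

Put $a:=\tau-b>0$. On the real axis, $\partial_1\Phi$ is positive at $\lambda$ and tends to $-\infty$, so it vanishes at some $\xi_*>\lambda$. Let $h:=(\xi_*^2+1-\lambda^2)^{1/2}$. By \eqref{ellpot}, we have $\lambda=a\xi_*(\xi_*+h)$. Multiplying by $h-\xi_*$ gives $\lambda(h-\xi_*)=a(1-\lambda^2)\xi_*$, which determines $\xi_*/h$. Since $P_\zeta$ is harmonic near $\xi_*$,
$$\partial_2^2P_\zeta(\xi_*)=-\partial_1^2P_\zeta(\xi_*)=\frac{\partial_1P_\zeta(\xi_*)}{h}=\frac{a\xi_*}{h}=\frac{a\lambda}{\lambda+a(1-\lambda^2)}.$$
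Together with \eqref{blambda}, this yields
$$
\bout=b-\frac{a\lambda}{\lambda+a(1-\lambda^2)}=\frac{(1-\tau)^2}{\tau}\,\lambda^2+O(\lambda^3).
$$
Thus $\bin$ and $\bout$ are analytic near $b=0$ and behave like positive multiples of $b^2$. This proves (2) for small $b_*$.

To prove (3), let $u\in\Y$ and take the variation $v:=u\zeta/\lambda\in\X$. Then $\Ima(\bar v\zeta')=u$. By \eqref{inside}, $\nabla\Phi(\zeta)\cdot v=\kappa u$ with $\kappa:=(1-\tau)\lambda/(1+\lambda^2)>0$. By Lemma \ref{potential}(3), the derivative in the direction $v$ is
$$\kappa u(\vt)+\frac1{2\pi}\int_\T\log|\zeta(\vt)-\zeta(\eta)|\,u(\eta)\,d\eta .$$
With $q:=\frac{\lambda-1}{\lambda+1}$, we have
$$\zeta(\vt)-\zeta(\eta)=\tfrac{1+\lambda}2(e^{i\vt}-e^{i\eta})(1-qe^{-i(\vt+\eta)}).$$
Expanding the logarithm shows that the operator multiplies $\cos k\vt$ by
$$\mu_k(\lambda)=\frac{(1-\tau)\lambda}{1+\lambda^2}-\frac{1+q^k}{2k},\qquad k\geq1 .$$
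Each $\mu_k$ is a rational function of $\lambda$. It tends to $-1/k$ as $\lambda\to\infty$, so it has finitely many zeros. Outside a countable set of values of $\lambda$, no $\mu_k$ vanishes. Since $\mu_k\to\kappa>0$ as $k\to\infty$, the operator is then invertible on $\Y$.
\end{proof}

\subsection{Bifurcation from concentric circles}

\begin{pro}\label{base}
For every $L\geq2$ and $m\geq1$, there is a regular state $\z\in\X_m^L$, made of $L$ nested curves, that has a site in the region between the two outermost curves. If $m=1$, it has a site in every region except possibly the innermost one.
\end{pro}

\begin{proof}
\textbf{The radial configuration.}
Take centered circles of radii $\rho_1>\dots>\rho_L$, with signs $\gamma_i=(-1)^{i-1}$. Their relative stream function $\psi_0$ is radial, and
$$2\psi_0'(r)/r=\sum_j\gamma_j\min\{1,\rho_j^2/r^2\}-2\Omega .$$
Set $\kappa_i:=\gamma_i\psi_0'(\rho_i)/\rho_i$. Then
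$$
2\kappa_i=\begin{cases}1-2\Omega-s_i,&i\text{ odd},\\ 2\Omega-s_i,&i\text{ even},\end{cases}
\qquad s_i:=\sum_{j>i}(-1)^{j-i-1}\frac{\rho_j^2}{\rho_i^2}.
$$
Fix $\rho_2=1$, and fix $\rho_3,\dots,\rho_L$ decreasing so fast that $\kappa_2,\dots,\kappa_L>0$. These numbers do not depend on the remaining parameter $t:=\rho_1^{-2}$. With $c:=1-s_2$, we have
$$\kappa_1=\tfrac12-\Omega-\tfrac c2t=\tfrac c2(t_*-t),\qquad t_*:=\frac{1-2\Omega}{c}.$$
Since $\kappa_2>0$, we have $c>1-2\Omega$, and so $0<t_*<1$. We take $t\in(0,t_*)$. Then $\rho_1>\rho_2$ and all the $\kappa_i$ are positive.

For small $u\in\Y_m^L$, let $z_i:=(\rho_i+\gamma_iu_i/\rho_i)e^{i\vt}$ and $\G(t,u):=\F(\z)$. Clearly $\G(t,0)=0$. By Lemma \ref{potential}(3), the variation $u=v\cos k\vt$, with $v\in\R^L$, changes the stream function at first order by
\begin{equation}\label{fvar}
-f(r)\cos k\vt,\qquad f(r):=\frac1{2k}\sum_jv_j\min\Big\{\frac r{\rho_j},\frac{\rho_j}r\Big\}^k .
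\end{equation}
Hence $D_u\G(t,0)$ acts on the $k$-th mode by the symmetric matrix
$$
M_k(t)=\diag(\kappa_i)-\frac1{2k}\Big(\min\Big\{\frac{\rho_i}{\rho_j},\frac{\rho_j}{\rho_i}\Big\}^k\Big)_{i,j}
=\begin{pmatrix}\kappa_1-\frac1{2k}&-\frac{t^{k/2}}{2k}w_k^{T}\\[1mm]-\frac{t^{k/2}}{2k}w_k&B_k\end{pmatrix}.
$$
Here $w_k:=(\rho_2^k,\dots,\rho_L^k)^T$, and the block $B_k$ does not depend on $t$.

\medskip\noindent
\textbf{Each mode is resonant for finitely many $t$.}
We claim that the polynomial
$$\det M_k(t)=\Big(\frac12-\Omega-\frac1{2k}-\frac c2t\Big)\det B_k-\frac{t^k}{4k^2}\,w_k\cdot\adj(B_k)w_k$$
is not identically zero. Suppose that it is. The constant term (if $k=1$) or the linear term (if $k\geq2$) gives $\det B_k=0$. It follows that $w_k\cdot\adj(B_k)w_k=0$ as well.

Then $\ker B_k$ contains a vector $v=(v_2,\dots,v_L)\neq0$ orthogonal to $w_k$. This is clear if the kernel has dimension at least two. If the kernel is spanned by $v$, it holds because $\adj B_k$ is a nonzero multiple of $vv^T$. Let $i$ be the first index with $v_i\neq0$. Then
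$$0=(B_kv)_i=\kappa_iv_i-\frac{\rho_i^{-k}}{2k}\,w_k\cdot v=\kappa_iv_i\neq0,$$
which is a contradiction.

\medskip\noindent
\textbf{Selection of a single resonant mode.}
For large $k$, the Neumann series shows that $B_k$ is invertible and that $B_k^{-1}$ has positive entries, bounded uniformly in $k$. We then have $\det M_k=\Sigma_k\det B_k$, where
$$\Sigma_k(t):=\frac c2(t_*-t)-\frac1{2k}-\frac{t^k}{4k^2}\,w_k\cdot B_k^{-1}w_k .$$
On $[0,t_*]$ we have $\Sigma_k'<0$, and for large $k$ we also have $\Sigma_k(0)>0>\Sigma_k(t_*)$. The unique zero of $\Sigma_k$ in this interval satisfies
$$t_k=t_*-\frac1{ck}+O(t_*^k).$$
Since $t_*<1$, the $t_k$ are strictly increasing for $k\geq k_0$, with $k_0$ large enough. By the previous step, the modes $k<k_0$ are resonant for only finitely many $t$. So, for all large $n$, the matrix $M_k(t_n)$ is invertible whenever $k\neq n$. The inverses are bounded uniformly, because $M_k(t_n)\to\diag(\kappa_i)$. We fix such an $n$ that is an odd multiple of $m$.

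The vector $v(t):=(1,\frac{t^{n/2}}{2n}B_n^{-1}w_n)$ has positive entries and satisfies $M_nv=(\Sigma_n,0,\dots,0)$. Thus $v:=v(t_n)$ spans $\ker M_n(t_n)$. Differentiating $\Sigma_n=v(t)\cdot M_n(t)v(t)$ at $t_n$ gives
\begin{equation}\label{transv}
v\cdot M_n'(t_n)v=\Sigma_n'(t_n)\neq0 .
\end{equation}

\medskip\noindent
\textbf{The bifurcating branch.}
Let $u^*:=v\cos n\vt$, and let $W$ be its orthogonal complement in $\Y_m^L$. The operator $D_u\G(t_n,0)$ is an isomorphism of $W$. The map
$$\widetilde\G(s,t,w):=s^{-1}\G\big(t,s(u^*+w)\big),\qquad w\in W,$$
extends smoothly to $s=0$ and vanishes at $(0,t_n,0)$. By \eqref{transv}, its derivative in $(t,w)$ is an isomorphism at this point. We obtain a smooth curve $(t(s),w(s))$ of zeros, and hence a smooth curve $\z(s)$ of zeros of $\F$.

For small $s\neq0$, the operator $D_{(t,w)}\widetilde\G$ is still onto, and it factors through $D\F(\z(s))$. So $D\F(\z(s))$ is onto. The gradient of the stream function does not vanish on the curves, because $\kappa_i>0$. Therefore $\z(s)$ is a regular state.

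\medskip\noindent
\textbf{The sites.}
Put $\rho_0:=\infty$, and consider the region $\rho_i<r<\rho_{i-1}$ at $s=0$. There the sign $\gamma$ in \eqref{hess} equals $\gamma_i$. The function $\gamma_i\psi_0'$ is positive at $\rho_i$ and negative near $\rho_{i-1}$, so it vanishes at some $r_i$ in between. At this radius $\psi_0''=\Delta\psi_0\neq0$.

Let $\vt_i:=0$ if $i$ is even. If $i$ is odd and $m=1$, let $\vt_i:=\pi$. In both cases $-\gamma_i\cos n\vt_i=1$. The critical point $r_ie^{i\vt_i}$ has $b=0$, and it continues to a real critical point of $\psi_{\z(s)}$. Near it we have, in $C^2$,
$$\psi_{\z(s)}=(\text{a radial function})-sf(r)\cos n\vt+O(s^2).$$
Here $f$ is given by \eqref{fvar} with $k=n$, and $f>0$ because $v$ has positive entries. At a critical point on the real axis, $\partial_2^2\psi=r^{-2}\partial_\vt^2\psi$. Hence
$$b(\z(s))=\frac{n^2f(r_i)}{r_i^2}\,s+O(s^2).$$
For small $s>0$ this number lies in $(0,b_*)$ and has nonzero derivative in $s$. Since $\z'(s)\in\ker D\F(\z(s))$, the point is a site.
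\end{proof}

\section{Insertion of a small component and proof of the main theorem}\label{sec:insert}

\begin{pro}\label{insert}
Let $p^0$ be a site of a regular state $\z^0=(z_1^0,\dots,z_J^0)$. Then there are regular states $(\z,z_{J+1})$, with $z_{J+1}\in\X$, such that:
\begin{enumerate}
\item $\z$ is arbitrarily close to $\z^0$, and the curve $z_{J+1}(\T)$ lies in an arbitrarily small disk centered at $p^0$;
\item this disk contains two sites of the new state, one inside and one outside the new curve;
\item any finitely many given sites of $\z^0$, different from the points $R^jp^0$, persist as nearby sites of the new state.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\gamma$, $\tau$, $p(\cdot)$ and $b(\cdot)$ be associated with $p^0$. Since $D(\F,b)(\z^0)$ is onto, there is a smooth curve $\beta\mapsto\z[\beta]$ through $\z^0$ with
$$\F(\z[\beta])=0,\qquad b(\z[\beta])=\beta .$$
Regularity and the given sites persist along this curve. After an arbitrarily small displacement along it, we may therefore assume that Proposition \ref{ellipse}(3) holds for $b^0:=b(\z^0)$. Set $\zeta^0:=\zeta_{b^0}$.

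\medskip\noindent
\textbf{The rescaled operator.}
For $(\z,\zeta)$ near $(\z^0,\zeta^0)$ and small $\eps>0$, add to $\z$ the curve
$$z_{J+1}:=p+\eps\zeta,\qquad p=p(\z).$$
As $p\neq0$, its $m$ rotated copies are disjoint. The new relative stream function is
\begin{equation}\label{psinew}
\widetilde\psi(x)=\psi_\z(x)+\gamma\eps^2\sum_{j=0}^{m-1}\int_{U_\zeta}\N\big(x-R^j(p+\eps y)\big)\,dy .
\end{equation}
Since $\nabla\psi_\z(p)=0$, Taylor's formula gives
\begin{equation}\label{blow}
\gamma\eps^{-2}\,\widetilde\psi(p+\eps\xi)=\phi(\xi)+\text{const},
\end{equation}
where
\begin{align*}
\phi(\xi):={}&P_\zeta(\xi)+\gamma\int_0^1(1-s)\,D^2\psi_\z(p+s\eps\xi)[\xi,\xi]\,ds\\
&+\sum_{j=1}^{m-1}\int_{U_\zeta}\N\big(p+\eps\xi-R^j(p+\eps y)\big)\,dy .
\end{align*}
Define
$$\G(\eps,\z,\zeta):=\big((\widetilde\psi\circ z_i)_{i\leq J},\ \phi\circ\zeta\big).$$
The formulas for $\widetilde\psi$ and $\phi$ make sense for small $\eps$ of either sign. By Lemma \ref{potential}, the map $\G$ is smooth near $(0,\z^0,\zeta^0)$. At $\eps=0$, identity \eqref{hess} shows that $\phi=\Phi_{b(\z),\zeta}+\text{const}$. Hence
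$$\G(0,\z,\zeta)=\big(\F(\z),\ \Phi_{b(\z),\zeta}\circ\zeta\big).$$
This map vanishes at $(\z^0,\zeta^0)$. Its derivative there is block triangular with surjective diagonal blocks, so it is onto. We obtain zeros $(\z^\eps,\zeta^\eps)\to(\z^0,\zeta^0)$ of $\G(\eps,\cdot)$ at which $D_{(\z,\zeta)}\G$ is onto.

For fixed $\eps>0$, the map $(\z,\zeta)\mapsto(\z,p(\z)+\eps\zeta)$ is a local diffeomorphism. By \eqref{blow}, it transforms $\G(\eps,\cdot)$ into the operator $\F$ of the enlarged configuration, up to the factor $\gamma\eps^{-2}$ in the last component. By continuity and Proposition \ref{ellipse}(1), $\nabla\widetilde\psi\neq0$ on all the curves. The enlarged configuration is thus a regular state, and (1) holds.

\medskip\noindent
\textbf{The sites.}
The nondegenerate critical points $0$ and $\xi_*$ of Proposition \ref{ellipse}(2) continue to real critical points of $\phi$. At these points, let $\widetilde b$ denote $\partial_2^2\phi$ and $-\partial_2^2\phi$, respectively. In each case $\widetilde b$ is a smooth function of $(\eps,\z,\zeta)$.

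By \eqref{blow}, $D^2\widetilde\psi=\gamma D^2\phi$. The pair $(\gamma,\tau)$ is unchanged outside the new curve and becomes $(-\gamma,1-\tau)$ inside it. So, for $\eps>0$, $\widetilde b$ is exactly the quantity $b$ of \eqref{hess} at the corresponding critical point of $\widetilde\psi$.

The curve $\beta\mapsto(\z[\beta],\zeta_\beta)$ consists of zeros of $\G(0,\cdot)$. Along it, $\widetilde b$ equals $\bin(\beta)$ or $\bout(\beta)$, which lies in $(0,b_*)$ and has positive derivative. Therefore
\begin{equation}\label{onto}
\widetilde b\in(0,b_*)\quad\text{and}\quad D_{(\z,\zeta)}(\G,\widetilde b)\ \text{ is onto}
\end{equation}
at $(0,\z^0,\zeta^0)$. Both conditions are open, so they hold at $(\eps,\z^\eps,\zeta^\eps)$ for small $\eps>0$. This proves (2).

Finally, let $p'$ be one of the sites in (3). Near $p'$, the function \eqref{psinew} is smooth in $(x,\eps,\z,\zeta)$ and equals $\psi_\z$ at $\eps=0$. The eigenvalue $\widetilde b$ at the continuation of $p'$ is therefore smooth, and at $\eps=0$ it depends only on $\z$. Since $p'$ is a site, the triangular structure gives \eqref{onto} at $(0,\z^0,\zeta^0)$. Openness now proves (3).
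\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The curves of a regular state are analytic, by the result quoted in Section \ref{sec:form}.

\medskip\noindent
\textbf{Prescribed topology.}
Take $m=1$. Order the boundary curves of $G$ by inclusion of their interiors, and choose a maximal chain of length $L\geq2$. Such a chain exists because $G$ has a hole. Its innermost curve encloses no other curve of $G$.

Proposition \ref{base} realizes this chain by a regular state with a site in every region but the innermost one. We add the remaining curves one at a time, each after all the curves that enclose it. Each of them must be placed in a prescribed region, which is never the innermost region of the chain. Proposition \ref{insert} does this. It leaves a site in that region, creates one in the new region, and preserves the sites in the other regions.

After finitely many steps we have a regular state whose curves are nested in the same way as those of $G$. By the Schoenflies theorem, a homeomorphism of the plane maps one family of curves onto the other. It maps $G$ onto the V-state. This proves (1).

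\medskip\noindent
\textbf{Finitely many symmetric holes.}
Let $m\geq1$. Proposition \ref{base} with $L=2$ gives a regular state $\z^0$ whose patch $D^0$ has one hole and contains a site $p_0$. Apply Proposition \ref{insert} repeatedly, each time at the site just created outside the new curve. We obtain regular states $\z^k$ whose patches $D^k$ are connected and $m$-fold symmetric, have $1+km$ holes, and contain a site $p_k$. This proves (2) for finite $k$.

\medskip\noindent
\textbf{Infinitely many holes.}
We run the same induction with additional smallness conditions. At stage $k$, choose a closed disk $K_k$ centered at $p_k$ and a closed ball $\mathcal B_k$ centered at $\z^k$, both of radius at most $2^{-k}$. We require that the disks $R^jK_k$ be pairwise disjoint. We also require that every element of $\mathcal B_k$ be a configuration, nested like $\z^k$, whose patch contains $K_k$.

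By Proposition \ref{insert}, we can choose $\z^{k+1}$ so that its old curves lie in the interior of $\mathcal B_k$, while its new curve and $p_{k+1}$ lie in the interior of $K_k$. We then take $K_{k+1}\subset K_k$, and we take $\mathcal B_{k+1}$ so small that all its elements have their old curves in $\mathcal B_k$ and their new curve in $K_k$. Each insertion changes the stream function by an arbitrarily small amount in $C^1_{\mathrm{loc}}$. We can therefore also keep the minimum of $|\nabla\psi|$ on each curve strictly above half of the value it had when that curve was created.

Each curve now converges in $H^4$ as $k\to\infty$. The limits of the curves present at stage $k$ form an element of $\mathcal B_k$. Call its patch $E_k$. All the other limit curves lie in $\bigcup_jR^jK_k$, and the disks $K_k$ shrink to a point $p_\infty$. The sets $E_k\setminus\bigcup_jR^jK_k$ are open, connected and increasing. Their union $D$ is connected and $m$-fold symmetric, and it has infinitely many holes. Its boundary consists of the limit curves and the $m$ points $R^jp_\infty$.

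Since $\one_{D^k}\to\one_D$ in $L^1$, with uniformly bounded supports, the relative stream functions converge in $C^1_{\mathrm{loc}}$ to that of $D$, which we call $\psi$. Passing to the limit gives $\operatorname{div}(\one_D\nabla^\perp\psi)=0$, so $D$ is a V-state. Each limit curve is isolated from the others, and on it $\psi$ is constant and $\nabla\psi\neq0$. Hence each of them is analytic.
\end{proof}

\section{An obstruction for highly symmetric patches}\label{sec:obs}

\begin{lem}\label{almostradial}
Let $m\geq3$ and let $D$ be a bounded $m$-fold symmetric set. Then $\N*\one_D=\Psi_0(r)+\Psi_1(r,\vt)$, where
$$\Psi_0'(r)=\frac{|D\cap B_r|}{2\pi r},\qquad|\Psi_1|\leq\frac{2r^2}{m^2-4},\qquad|\partial_r\Psi_1|\leq\frac{2mr}{m^2-4}.$$
\end{lem}

\begin{proof}
Write $x=re^{i\vt}$, $y=\rho e^{i\eta}$, $t=\min\{r/\rho,\rho/r\}^m$ and $\varphi=m(\vt-\eta)$. By symmetry, the kernel $\log|x-y|$ may be replaced by
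$$\frac1m\log|x^m-y^m|=\log\max\{r,\rho\}+\frac1m\log|1-te^{i\varphi}| .$$
The two terms define $\Psi_0$ and $\Psi_1$. The radial derivative of the second term is $\pm\frac1r\Rea\frac{te^{i\varphi}}{1-te^{i\varphi}}$.

Both $\log|1-te^{i\varphi}|$ and $-\Rea\frac{te^{i\varphi}}{1-te^{i\varphi}}$ have zero mean in $\eta$ and are at most $t$. The integral of such a function over any subset of $\T$ is at most $2\pi t$ in absolute value. It remains to use $\int_0^\infty t\rho\,d\rho=2mr^2/(m^2-4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Put $\delta:=\frac12-\Omega$. Then $\frac5m\leq\delta<\frac12$, so $m\geq11$. A boundary curve through the origin would be invariant under $R$, and so would its tangent line. Hence $0\notin\partial D$. By Brouwer's theorem, the origin is enclosed by the outer curve. It therefore lies in $D$ or in a hole.

Suppose that $0\in D$. After a dilation, $\operatorname{dist}(0,\partial D)=1$. Set $r_1:=1+\frac\delta2<\frac54$ and $\psi_0:=\Psi_0-\frac\Omega2r^2$, so that $\psi=\psi_0+\Psi_1$. For $r\leq1$ we have $\psi_0'=\delta r$. For $1\leq r\leq r_1$,
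$$\frac{\psi_0'(r)}r\geq\frac1{2r^2}-\Omega\geq\delta-(r-1)\geq\frac\delta2 .$$
Since $\frac\delta2\geq\frac5{2m}>\frac{2m}{m^2-4}$, Lemma \ref{almostradial} gives
\begin{equation}\label{nocrit}
\partial_r\psi>0\qquad\text{for }0<r\leq r_1 .
\end{equation}
Let $\Gamma$ be a boundary curve that meets the unit circle. If $\Gamma$ also met $\{r=r_1\}$, then the constancy of $\psi$ on $\Gamma$ would give
$$\frac{25}{4m^2}\leq\frac{\delta^2}4\leq\psi_0(r_1)-\psi_0(1)\leq\frac{2(1+r_1^2)}{m^2-4}<\frac{41}{8(m^2-4)},$$
which is false for $m\geq11$. Thus $\Gamma\subset B_{r_1}$.

Every boundary curve encloses a critical point of $\psi$. By \eqref{nocrit}, a boundary curve contained in $B_{r_1}$ must enclose the origin, so it cannot bound a hole. It follows that $\Gamma$ is the outer curve. But then all the boundary curves lie in $B_{r_1}$, and $D$ has no hole. This is a contradiction.

So the origin lies in a hole. By Brouwer's theorem, no other hole is invariant under a nontrivial power of $R$. The other holes therefore fall into orbits of $m$ elements.
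\end{proof}

\section{Collapsing polygons in the whole range of scales}\label{sec:poly}

Rotation by $\pi/m$ turns a solution with $\sigma=0$ into one with $\sigma=1$ and preserves the symmetries of $\mathcal D_1$. We may therefore assume $\sigma=0$. The restrictions on $\alpha$ disappear once the distance $d$, the ratio $\ell$ of size to distance, and the number $\mu=(\frac12-\Omega)^{-1}$ are treated as independent small parameters.

\subsection{The scaled operator}
As in \cite{BCGHM26}, we use the parametrizations
$$z=\sqrt{1+2f_1}\,e^{i\vt},\qquad\zeta=\sqrt{1+2f_2}\,e^{i\vt},\qquad f_1\in\Y_m,\quad f_2\in\Pi\Y,$$
where $\Pi$ is the projection onto the modes $k\geq2$. Then $|U_z|=|U_\zeta|=\pi$. For $\mu,\ell,d>0$ and $g\in\R$, consider
\begin{equation}\label{ansatz}
\omega_0=\one_{U_z}-\frac{g}{\mu\ell^2}\sum_{j=0}^{m-1}\one_{dR^j(1+\ell U_\zeta)},\qquad\Omega=\frac12-\frac1\mu .
\end{equation}
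With $H_z:=P_z-\frac14|x|^2$, the relative stream function satisfies
\begin{equation}\label{mupsi}
\mu\psi(x)=\frac12|x|^2+\mu H_z(x)-gd^2\sum_{j=0}^{m-1}\int_{U_\zeta}\N\big(x-dR^j(1+\ell y)\big)\,dy .
\end{equation}
Since $m\geq2$, symmetry gives $\nabla H_z(0)=0$. Hence, up to an additive constant,
$$\mu d^{-2}\psi\big(d(1+\ell y)\big)=\phi(y):=V(1+\ell y)-gP_\zeta(y),$$
where
$$V(\xi):=\frac12|\xi|^2+\mu\int_0^1(1-s)D^2H_z(sd\xi)[\xi,\xi]\,ds-g\sum_{j=1}^{m-1}\int_{U_\zeta}\N\big(\xi-R^j(1+\ell y)\big)\,dy .$$
Define $\G=(\G_1,\G_2,\G_3)\in\Y_m\times\Pi\Y\times\R$ by
$$\G_1:=(\mu\psi)\circ z,\qquad\G_2:=\Pi(\phi\circ\zeta),\qquad\G_3:=\int_{U_\zeta}(\partial_1V)(1+\ell y)\,dy .$$
Here $\mu\psi$ stands for the right-hand side of \eqref{mupsi}. By Lemma \ref{potential}, $\G$ is smooth in $(\mu,\ell,d;f_1,f_2,g)$ near $(0,0,0;0,0,g_0)$, where $g_0:=4/(m-1)$.

If $\G=0$ and $f_2$ is small, then \eqref{ansatz} rotates. Indeed, $\G_2=0$ gives $\phi\circ\zeta=a_0+a_1\cos\vt$. The kernel $\nabla\N$ is odd, so $\int_{U_\zeta}\nabla P_\zeta=0$. Green's formula then yields
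$$a_1\int_\T\cos\vt\,\Ima\zeta'(\vt)\,d\vt=\int_{U_\zeta}\partial_1\phi=\ell\,\G_3=0 .$$
The integral on the left is close to $\pi$, so $a_1=0$. By symmetry, $\psi$ is constant on all the interfaces.

\subsection{Proof of Theorem \ref{polytheo}}
For $f_1=f_2=0$, the function $H_z$ is constant on the closed unit disk. By the mean value property,
$$V(\xi)=\frac12|\xi|^2-\frac g2\sum_{j=1}^{m-1}\log|\xi-R^j|$$
near $\xi=1$. Since $\partial_1V$ is harmonic there and $\Rea\frac1{1-R^j}=\frac12$, we get
$$\G_3=\pi\,\partial_1V(1)=\pi(1-g/g_0).$$
Moreover $\G_1=O(d^2)$. Also $\G_2=O(\ell^2)$, because $\Pi$ removes the affine part of $V$. Thus
\begin{equation}\label{residual}
\|\G(\mu,\ell,d;0,0,g_0)\|\leq C(d^2+\ell^2).
\end{equation}
At $\mu=\ell=d=0$, we have
$$\G_1=f_1,\qquad\G_2=-g\,\Pi(P_\zeta\circ\zeta),\qquad\G_3=\pi(1-g/g_0).$$
By Lemma \ref{potential}(3), the derivative of $\G_2$ at $(f_2,g)=(0,g_0)$ multiplies the $k$-th mode of $f_2$ by $-g_0(\frac12-\frac1{2k})$, for $k\geq2$. Its derivative in $g$ vanishes there. So $D_{(f_1,f_2,g)}\G$ is an isomorphism. The implicit function theorem and \eqref{residual} give smooth functions $f_1,f_2,g$ of the small parameters $(\mu,\ell,d)$ that solve $\G=0$ and satisfy
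\begin{equation}\label{est}
\|f_1\|_{H^4}+\|f_2\|_{H^4}+|g-g_0|\leq C(d^2+\ell^2).
\end{equation}
On the outer curve $\mu\nabla\psi$ is close to $x$, and on $\zeta(\T)$ the gradient $\nabla\phi$ is close to $-g_0y/2$. Neither vanishes, so the interfaces are analytic.

For $t\in[\frac12,2]$, set $\ell=t\eps/d$, $\mathcal D_1=U_z$ and $\mathcal D_2=tU_\zeta$. The vorticity \eqref{ansatz} coincides with \eqref{polygon} if and only if
\begin{equation}\label{match}
\mu t^2=\pi d^2\,g(\mu,t\eps/d,d).
\end{equation}
In case (a), we take $\mu^{-1}=\frac12+\frac{m-1}{4\pi d^2}$. Then \eqref{match} reads $t^2=(g_0^{-1}+\frac\pi2d^2)\,g$. By \eqref{est}, the right-hand side is $1+O(\chi)$, uniformly in $t$. The intermediate value theorem gives a solution $t=1+O(\chi)$.

In case (b), we take $t=1$ and solve \eqref{match} for $\mu\in(0,2\pi g_0d^2)$ in the same way. Then
$$\Omega=\frac12-\frac1{\pi d^2g}=\frac{1-m}{4\pi d^2}\,(1+O(\chi)).$$
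In both cases, the geometric assertions follow from \eqref{est} and the smallness of $d$ and $\ell$. \qed

\appendix
\section{Technical results and integral formulas}\label{app}

Regularity results of the following kind are standard in H\"older spaces; see \cite{HMV13}. We give a short proof in our setting.

\begin{lem}\label{potential}
Let $z$ range over the open set of counterclockwise embeddings in $H^4(\T;\C)$.
\begin{enumerate}
\item The maps $z\mapsto\nabla P_z\circ z\in H^3$ and $z\mapsto P_z\circ z\in H^4/\R$ are $C^\infty$.
\item Let $Q_z$ be $P_z$ or any of its spatial derivatives. Then $Q_z(x)$ is $C^\infty$ in $(z,x)$ for $x\notin z(\T)$. The map $(z,\widetilde z)\mapsto Q_z\circ\widetilde z\in H^4$ is $C^\infty$ on the set of $\widetilde z\in H^4(\T;\C)$ with $\widetilde z(\T)\cap z(\T)=\varnothing$. Likewise, $\int_{U_z}k(x,y)\,dy$ and $\int_{U_z}k(\widetilde z(\cdot),y)\,dy\in H^4$ are $C^\infty$ in all variables and parameters, provided that the kernel $k$ is smooth for $y$ in a disk containing $\overline{U_z}$.
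\item For $v\in H^4(\T;\C)$ and $u:=\Ima(\bar vz')$,
$$\frac{d}{ds}\Big|_{s=0}P_{z+sv}(x)=S(x):=\frac1{2\pi}\int_\T\log|x-z(\eta)|\,u(\eta)\,d\eta .$$
The derivative of $P_z\circ z$ in the direction $v$ is $(\nabla P_z\circ z)\cdot v+S\circ z$.
\end{enumerate}
\end{lem}

\begin{proof}
The spaces $H^s(\T)$ and $H^s(\T^2)$, $s=3,4$, are Banach algebras on which composition with a smooth function is a $C^\infty$ map. Moreover, integration in $\eta$ against a function in $L^2(\T)$ is a bounded bilinear map from $H^s(\T^2)\times L^2(\T)$ to $H^s(\T)$.

(1) Set
$$q(\vt,\eta):=\frac{z(\vt)-z(\eta)}{e^{i\vt}-e^{i\eta}}.$$
For $z=e^{ik\vt}$, this is a sum of $|k|$ distinct monomials $\pm e^{i(a\vt+b\eta)}$ with $a+b=k-1$ and $|a|,|b|\leq|k|$. Hence $z\mapsto q$ is linear and bounded from $H^4(\T)$ to $H^3(\T^2)$. If $z$ is an embedding, then $q$ has no zeros. The Cauchy--Pompeiu formula gives
$$(\partial_1-i\partial_2)P_z(x)=\frac1{4\pi i}\oint_{\partial U_z}\frac{\bar x-\bar y}{y-x}\,dy ,$$
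and at $x=z(\vt)$ the right-hand side equals
$$\frac1{4\pi i}\int_\T\frac{\overline{q(\vt,\eta)}}{q(\vt,\eta)}\,e^{-i(\vt+\eta)}z'(\eta)\,d\eta .$$
This depends smoothly on $z$, with values in $H^3$. So does $\partial_\vt(P_z\circ z)=(\nabla P_z\circ z)\cdot z'$, which proves (1).

(2) By the divergence theorem,
$$P_z(x)=\frac1{4\pi}\int_\T\Big(\log|z(\eta)-x|-\frac12\Big)\Ima\big(\overline{(z(\eta)-x)}\,z'(\eta)\big)\,d\eta .$$
If $K$ is a primitive of $k$ in $y_1$, then
$$\int_{U_z}k(x,y)\,dy=\int_\T K(x,z(\eta))\Ima z'(\eta)\,d\eta .$$
In both formulas, a smooth function of $x$ and $z(\eta)$ is integrated against a component of $z'(\eta)$. The facts recalled at the beginning of the proof therefore apply.

(3) The first identity is the formula for differentiating an integral over a moving domain, since $u\,d\eta$ is the normal velocity times the arc length element. The convergence is locally uniform in $x$, because the logarithm is uniformly integrable along the curves $z+sv$. The second identity follows from this and from $P_z\in C^1(\C)$.
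\end{proof}

\end{document}
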